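\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.72,0.74},marginratio={1:1}]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gep}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\p}{\mathrm{P}}
\newcommand{\e}{\mathrm{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}

\title[Localization of the Ising interface by a defect plane]
{Localization of the three-dimensional Ising interface\\ by an arbitrarily weak defect plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

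\begin{document}

\begin{abstract}
We consider the Ising model on $\Z^3$ below its critical temperature, with boundary
conditions that force a horizontal interface. The bonds crossing one horizontal plane
are weakened by a factor $1-\gep$. In the planar model, every $\gep>0$ is known to bind
the interface to the defect. In three dimensions this was known only at temperatures where
the interface is already rigid without the defect, which leaves out the whole of the
conjectured rough phase. We prove that the critical strength is $\gep_c=0$ at
\emph{every} subcritical temperature. The defect lowers the surface tension by at least
$c\,\gep/\log(2/\gep)$, which is optimal up to the logarithm, and Dobrushin boundary
conditions produce a Gibbs state with a sharp interface. The bound on the surface tension
also holds for inhomogeneous, and in particular random, defects.
\end{abstract}

\maketitle

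\section{Introduction}

We consider the interface between the two phases of the three-dimensional Ising model in
the presence of a plane of weakened bonds, which we call the \emph{defect}. The interface
saves energy by lying on the defect, but it has to give up entropy to stay there. We
determine which of the two effects prevails, for every subcritical temperature and every
strength of the defect.

\subsection{The model}

We write the sites of $\Z^3$ as $x=(u,k)$ with $u\in\Z^2$ and $k\in\Z$, and we call
$\Z^2\times\{k\}$ the \emph{layer} $k$. Given $\gep\in[0,1]$, the coupling of a
nearest-neighbor bond is
\begin{equation}\label{eq:J}
 J_{xy}\;:=\;\begin{cases}1-\gep&\text{if }\{x,y\}=\{(u,0),(u,1)\}\text{ for some }u,\\
 1&\text{otherwise.}\end{cases}
\end{equation}
We also consider \emph{inhomogeneous} defects $\gep=(\gep_u)_{u\in\Z^2}$, for which
$1-\gep$ is replaced by $1-\gep_u\in[0,1]$ in \eqref{eq:J}. Unless we say so, $\gep$ is a
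constant.

Let $D_n\subset\Z^2$ be a square of $n\times n$ sites, centered as nearly as possible at the
origin, and let $\Lambda_{n,h}:=D_n\times\{1-h,\dots,h\}$. A configuration
$\sigma\in\{-1,1\}^{\Lambda_{n,h}}$ has weight
\[
 \exp\Big(\beta\sum_{\{x,y\}\cap\Lambda_{n,h}\ne\emptyset}J_{xy}\,\sigma_x\sigma_y\Big),
\]
where the spins outside $\Lambda_{n,h}$ are prescribed in one of two ways:
\begin{itemize}
\item the \emph{plus} boundary condition, in which they are all equal to $+1$;
\item the \emph{Dobrushin} boundary condition, in which they are equal to $+1$ in the layers
$k\ge1$ and to $-1$ in the layers $k\le0$.
\end{itemize}
The partition functions are denoted by $Z^+_{n,h}(\gep)$ and $Z^\pm_{n,h}(\gep)$, and the
expectations by $\av{\cdot}^+_{n,h,\gep}$ and $\av{\cdot}^\pm_{n,h,\gep}$. Throughout the
paper we fix $\beta>\beta_c$, the critical inverse temperature of the Ising model on $\Z^3$
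without defect.

\subsection{Free energy and localization}

The cost of the interface is measured by the \emph{surface tension}
\begin{equation}\label{eq:tau}
 \tau(\gep)\;:=\;\lim_{n\to\infty}\tau_{n,n}(\gep),\qquad
 \tau_{n,h}(\gep)\;:=\;\frac1{n^2}\log\frac{Z^+_{n,h}(\gep)}{Z^\pm_{n,h}(\gep)}\,.
\end{equation}
The existence of the limit is recalled in \S\ref{sec:basic}. The \emph{free energy} of
pinning and the \emph{critical strength} are
\[
 F(\gep)\;:=\;\tau(0)-\tau(\gep),\qquad \gep_c\;:=\;\sup\{\gep\in[0,1]:\,F(\gep)=0\}\,.
\]
The function $F$ is nondecreasing, and the interface is called \emph{localized} when
$F(\gep)>0$. The derivative of $F$ is proportional to the excess density of unsatisfied
bonds that the interface creates on the defect, see \eqref{eq:Fint}. Thus localization
means that the interface has a positive density of contacts with the defect.

It is easy to see that $\gep_c<1$, because $\tau(\gep)\le2\beta(1-\gep)$ while
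$\tau(0)>0$ by \cite{LP}. The question is whether $\gep_c=0$. The following was known.
\begin{itemize}
\item On $\Z^2$ the answer is yes. This was found by Abraham \cite{A} through an exact
computation, and Ott and Velenik \cite{OV} proved it for all Potts models. Defects of
dimension larger than one, and random couplings along the defect, are among the extensions
left open in \cite{OV}.
\item The answer is yes, by correlation inequalities, whenever the interface is
\emph{rigid} without the defect (see Remark~\ref{rem:sharp}). On $\Z^d$ with $d\ge4$,
Jiang and Lang \cite{JL} recently proved rigidity for all $\beta>\beta_c$. On $\Z^3$,
rigidity holds for large $\beta$ \cite{D}, and more precisely for $\beta$ above the critical
value of the planar model \cite{vB}.
\item The answer is yes for the two-dimensional Gaussian free field \cite{DMRR,BV}, which
is the usual effective model of a rough interface. See \cite{V} for a survey.
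\end{itemize}
On $\Z^3$ the interface is expected to be rough, that is not rigid, on a whole interval of
values of $\beta$ above $\beta_c$. In that range no expansion and no effective description
of the interface is available, and to our knowledge the question was open. Our main result
settles it.

\begin{thm}\label{th:main}
For every $\beta>\beta_c$ one has $\gep_c=0$. More precisely, there is $c=c(\beta)>0$ such
that
\begin{equation}\label{eq:main}
 \frac{c\,\gep}{\log(2/\gep)}\;\le\;F(\gep)\;\le\;2\beta\,\gep\qquad
 \text{for all }\gep\in(0,1]\,.
\end{equation}
Moreover, for every inhomogeneous defect with
$\bar\gep:=\liminf_{n}n^{-2}\sum_{u\in D_n}\gep_u>0$,
\begin{equation}\label{eq:inhom}
 \limsup_{n\to\infty}\tau_{n,n}(\gep)\;\le\;\tau(0)-\frac{c\,\bar\gep}{\log(2/\bar\gep)}\,.
\end{equation}
\end{thm}

For instance, \eqref{eq:inhom} applies almost surely when each bond of the defect plane is
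deleted independently with an arbitrarily small positive probability.

Localization is also visible in the infinite-volume states. The limit
$M_\gep(k):=\lim_n\av{\sigma_{(u,k)}}^\pm_{n,n,\gep}$ exists and does not depend on $u$
(see \S\ref{sec:gibbs}). Our second result says that the interface is sharp in the sense of
van Beijeren \cite{vB}.

\begin{thm}\label{th:gibbs}
For every $\beta>\beta_c$, $\gep\in(0,1]$ and $k\ge1$,
\[
 M_\gep(k)\;=\;-M_\gep(1-k)\;\ge\;M_\gep(1)\;>\;0\,.
\]
In particular, no limit point of $\av{\cdot}^\pm_{n,n,\gep}$ is a mixture of the plus and
minus states.
\end{thm}

\begin{rem}\label{rem:idea}
The scheme of the proof resembles that of Borecki and Caravenna \cite{BC}, who showed that
$\gep_c=0$ for a chain with mixed gradient and Laplacian interaction. They observed that
no precise description of the unpinned model is needed. A reflection argument turns a rough
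bound on the width of the chain into a lower bound on the probability of contact. The
partition function is then bounded from below by forcing the chain back to the defect in a
way that makes it factorize. Their argument is insensitive to the part of the interaction
that is not of gradient type.

Our proof has analogous steps. The horizontal bonds play the role of the gradient interaction,
the vertical ones are absorbed in the law of a single column, and the factorization takes
place along a grid. The grid has a cost per unit area, which must be smaller than the gain.
Bounding this cost is the main additional difficulty.
\end{rem}

\subsection{Organization of the paper}

The proof has two parts.
\begin{itemize}
\item In section~\ref{sec:fold} we study the model without defect. We show that in a box of
side $n$ the density of contacts with the middle plane is at least $c/\log n$, and that the
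finite-size correction to the surface tension is polynomially small.
\item In section~\ref{sec:lb} we combine these estimates into a lower bound on the
partition function, and we deduce Theorems~\ref{th:main} and~\ref{th:gibbs}.
\end{itemize}
Three lemmas on the supercritical phase are proved in Appendix~\ref{sec:app}.

\subsection{Notation and known results}\label{sec:basic}

The constants $c,C\in(0,\infty)$ depend only on $\beta$ and may change from line to line.
We set $y_-:=\max(-y,0)$, $\T_L:=(\Z/L\Z)^2$, $Q_r(x):=x+\{-r,\dots,r\}^3$ and
$Q_r:=Q_r(0)$. A \emph{ferromagnet} is an Ising measure on a finite graph with nonnegative
couplings; the factor $\beta$ is included in its couplings and fields. The superscript
$\mathrm f$ denotes free boundary conditions. We use freely the Griffiths (GKS) and FKG
inequalities and the Edwards--Sokal coupling \cite{FV,G}. We also need the following
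results, of which the last three concern the model without defect at $\beta>\beta_c$.

\begin{enumerate}
\item[(R1)] \emph{Lebowitz's inequality} \cite{L77}. For two ferromagnets with the same
couplings and with fields satisfying $|a'_x|\le a_x$ for all $x$, one has
$|\av{\sigma_x}_{a'}|\le\av{\sigma_x}_a$ and
\[
 \av{\sigma_x\sigma_y}_a-\av{\sigma_x\sigma_y}_{a'}\;\ge\;
 \big|\av{\sigma_x}_a\av{\sigma_y}_{a'}-\av{\sigma_y}_a\av{\sigma_x}_{a'}\big|\,.
\]

\item[(R2)] \emph{Infrared bound} \cite{FSS,Bi}. Let $L$ be even, let $\nu$ be any finite
measure on $\{-1,1\}^N$, and let $(\xi_u)_{u\in\T_L}$ have law proportional to
$\exp(\beta\sum_{\{u,v\}}\xi_u\cdot\xi_v)\prod_u\nu(\dd\xi_u)$, the sum being over
nearest-neighbor bonds. For $w\in\R^N$ and $p\in\frac{2\pi}L\T_L\setminus\{0\}$,
\[
 \e\,\Big|\sum_{u}e^{ip\cdot u}\,w\cdot\xi_u\Big|^2\;\le\;
 \frac{L^2\,\|w\|_2^2}{2\beta\,(2-\cos p_1-\cos p_2)}\,.
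\]

\item[(R3)] \emph{Order in slabs} \cite{Bo,Se}. There is $\ell$ such that
$\av{\sigma_0\sigma_x}^{\mathrm f}_S\ge c$ for all $N$ and all
$x\in S:=\{-\ell,\dots,\ell\}\times\{-N,\dots,N\}^2$.

\item[(R4)] \emph{Local uniqueness and mixing}. Let $\phi^0$ and $\phi^1$ be the free and
wired FK--Ising measures on $Q_{8r}$. With $\phi^0$-probability at least $1-C/r$, all open
paths in $Q_{2r}$ of diameter at least $r$ belong to one cluster (\cite[Theorem~3.1]{P}
together with \cite{Bo}). For every bond $e$ of $Q_{2r}$ one has
$\phi^1(\omega_e)-\phi^0(\omega_e)\le Cr^{-4}$ \cite[Proposition~1.5]{DGR}.

\item[(R5)] \emph{Uniqueness near a wall} (\cite[Appendix~A]{Se}, based on \cite{MMP,FP}).
Put a field $\eta>0$ on the bottom face of $\{-K,\dots,K\}^2\times\{0,\dots,K\}$. Let
$\delta_K(\eta)$ be the difference between the magnetizations at the origin with plus and
with free boundary conditions on the other five faces. Then $\delta_K(\eta)\to0$ as
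$K\to\infty$.
\end{enumerate}

Some standard facts follow from (R1). Add a field $\eta\ge0$ at a site in $Z^+$, and a field
$\eta$ or $-\eta$ at the same site in $Z^\pm$. The logarithm of $Z^+/Z^\pm$ is then
nondecreasing in $\eta$. Letting $\eta\to\infty$, we see that \emph{freezing} spins to their
plus and Dobrushin values, respectively, can only increase $Z^+/Z^\pm$.

Let $N>n$, $h'\ge h$ and $j:=\lfloor(N+1)/(n+1)\rfloor$. The box $\Lambda_{N,h'}$ contains
$j^2$ horizontal translates of $\Lambda_{n,h}$, no two of them adjacent. Freezing all other
spins gives, for any inhomogeneous defect,
\begin{equation}\label{eq:tile}
 N^2\,\tau_{N,h'}(\gep)\;\le\;n^2\sum_{i=1}^{j^2}\tau^{(i)}_{n,h}(\gep)
 \;+\;2\beta\,(N^2-j^2n^2)\,.
\end{equation}
Here $\tau^{(i)}_{n,h}\ge0$ is the quantity \eqref{eq:tau} for the $i$-th translate, and the
last term accounts for the defect bonds of the frozen columns. For constant $\gep$ we get
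$\limsup_N\tau_{N,h'}(\gep)\le\tau_{n,h}(\gep)+4\beta/n$, where $h'\ge h$ may depend on $N$.
In particular the limit in \eqref{eq:tau} exists.

Finally, let $\theta_{L,N}:=L^{-2}\log(Z^+/Z^\pm)$ for the model without defect on
$\T_L\times\{1,\dots,N\}$, with plus spins above, and with plus or minus spins below. Lateral
boundary conditions involve only $O(LN)$ bonds. Hence $\theta_N:=\lim_L\theta_{L,N}$ exists,
and
\begin{equation}\label{eq:lateral}
 |\theta_{L,N}-\theta_N|\le CN/L,\qquad|\tau_{n,h}(0)-\theta_{2h}|\le Ch/n\,.
\end{equation}
Freezing the top layer shows that $\theta_N$ is nonincreasing. By \eqref{eq:tile},
$\tau(0)\le\theta_{2h}\le\tau_{h,h}(0)+4\beta/h$. Therefore $\theta_N\downarrow\tau(0)$.

\section{A folding viewpoint}\label{sec:fold}

We compare each spin with its mirror image in a horizontal plane. The variables we use are
those of \cite{L74,vB,MM}.

\subsection{Folded models}

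Let $V$ be a finite set and let $V'=\{x':x\in V\}$ be a copy of it. A \emph{folded model} is
a ferromagnet on $V\cup V'$ with
\begin{itemize}
\item the same coupling $K_{xy}$ between $x$ and $y$ as between $x'$ and $y'$;
\item a coupling $\kappa_x$ between $x$ and $x'$, and no other coupling between $V$ and $V'$;
\item fields $a_x$ at $x$ and $a'_x$ at $x'$, such that $a_x\ge|a'_x|$.
\end{itemize}
We set
\[
 s_x:=\tfrac12(\sigma_x-\sigma_{x'}),\quad t_x:=\tfrac12(\sigma_x+\sigma_{x'}),\quad
 p_x:=a_x-a'_x\ge0,\quad q_x:=a_x+a'_x\ge0\,.
\]
Exactly one of $s_x,t_x$ is nonzero, and the weight of a configuration is proportional to
\begin{equation}\label{eq:st}
 \exp\Big(\sum_{\{x,y\}}2K_{xy}(s_xs_y+t_xt_y)+\sum_x\big(p_xs_x+q_xt_x-2\kappa_xs_x^2\big)\Big).
\end{equation}
The next inequalities are of classical type \cite{L74,MM}. We include their short proof.

\begin{prop}\label{pr:mono}
In a folded model the following hold for all $x,y\in V$ and $U\subseteq V$.
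\begin{enumerate}
\item[(i)] $\av{s_x}$ and $\av{s_x^2}$ are nonnegative, nondecreasing in $p_y$, and
nonincreasing in $q_y$ and in $\kappa_y$.
\item[(ii)] $\big\langle\exp(-2\sum_{z\in U}q_zt_z)\big\rangle\le1$.
\item[(iii)] $\av{s_y}\ge\av{s_x}\av{s_xs_y}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A:=\{x:s_x\ne0\}$. Given $A$, the fields $s$ on $A$ and $t$ on $V\setminus A$ are
independent ferromagnets with nonnegative fields. Denote their partition functions by
$Z_s(A)$ and $Z_t(V\setminus A)$. The law of $A$ is proportional to
$Z_s(A)Z_t(V\setminus A)\prod_{x\in A}e^{-2\kappa_x}$. For $x\notin A$,
\[
 \frac{Z_s(A\cup\{x\})}{Z_s(A)}\;=\;2\,\Big\langle\cosh\Big(p_x+\sum_{y\in A}2K_{xy}s_y\Big)
 \,\Big|\,A\Big\rangle,
\]
and this is nondecreasing in $A$ by GKS. The same holds for $Z_t$. So the law of $A$
satisfies the FKG lattice condition.

Let $f$ be $s_x$ or $s_x^2$. By GKS, $\av{f|A}$ and $\av{s_y|A}$ are nonnegative and
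nondecreasing in $A$, $\av{t_y|A}$ is nonincreasing in $A$, and
$\av{fs_y|A}\ge\av{f|A}\av{s_y|A}$. The FKG inequality for $A$ now gives
$\Cov(f,s_y)\ge0$, $\Cov(f,t_y)\le0$ and $\Cov(f,s_y^2)\ge0$. This is (i).

Changing the sign of some fields does not increase $Z_t(V\setminus A)$, which gives (ii).
For (iii), GKS gives $\av{s_y|A}\ge\av{s_x|A}\av{s_xs_y|A}$. Both factors are nondecreasing in
$A$, and we apply FKG again.
\end{proof}

The fields $a'_x$ may be negative, so that GKS does not apply to $\sigma$ itself. The
following proposition removes the negative fields, outside a random set whose density is
$\av{s_x}$. It is an Edwards--Sokal construction for $s$, in the spirit of cluster swapping
\cite{Sh}.

\begin{prop}\label{pr:cluster}
A folded model can be coupled with a random set $\cC\subseteq V$ in such a way that $s_x=1$
on $\cC$ and $\p(x\in\cC)=\av{s_x}$, and the following holds. Given $\cC$, the spins
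$\sigma_x,\sigma_{x'}$ with $x\notin\cC$ form a ferromagnet with \emph{nonnegative} fields, in
which the couplings $K_{xy}$ are unchanged and the coupling between $x$ and $x'$ is
\[
 \kappa_x+\tfrac12p_x+\sum_{y\in\cC}K_{xy}\,.
\]
\end{prop}

\begin{proof}
In \eqref{eq:st} we substitute
\begin{align*}
 e^{2K_{xy}s_xs_y}&=e^{-2K_{xy}s_x^2s_y^2}\big(1+(e^{4K_{xy}}-1)\ind_{\{s_x=s_y\ne0\}}\big),\\
 e^{p_xs_x}&=e^{-p_xs_x^2}\big(1+(e^{2p_x}-1)\ind_{\{s_x=1\}}\big),
\end{align*}
and expand the brackets. We declare the bond $\{x,y\}$, or the bond from $x$ to an additional
ghost vertex, \emph{open} when the second term of the corresponding bracket is selected. Let
$\cC$ be the set of sites joined to the ghost by open bonds. Then $s=1$ and $t=0$ on $\cC$.

Condition on $\cC$, and let $x\notin\cC$. The bonds from $x$ to $\cC$ and to the ghost are
closed. They contribute the factor $\exp(-(p_x+2\sum_{y\in\cC}K_{xy})s_x^2)$. Summing over
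the bonds with both ends outside $\cC$ restores their original weights. Since
$s_x^2=(1-\sigma_x\sigma_{x'})/2$, we obtain the stated ferromagnet, with field $q_x/2$ at both
$x$ and $x'$. This ferromagnet is invariant under $s\mapsto-s$, so
$\av{s_x}=\p(x\in\cC)$.
\end{proof}

\subsection{An auxiliary model in a slab}\label{sec:aux}

Let $H$ be a large integer and set
\[
 \lambda:=H^{-4},\qquad L:=2H^4\,.
\]
The \emph{auxiliary model} is the Ising model without defect on
$\T_L\times\{1-H,\dots,H\}$, with plus spins above, minus spins below, field $\lambda$ in
the layers $k\ge1$ and field $-\lambda$ in the layers $k\le0$. We write $\e$ for its
expectation and $m(k):=\e\,\sigma_{(0,k)}$. By symmetry, $m(1-k)=-m(k)$.

For $0\le k\le H-1$ this model can be \emph{folded at level $k$}, as follows. Take
\[
 V:=\T_L\times\{k+1,\dots,k+2H\},\qquad(u,k+j)':=(u,k+1-j)\,,
\]
with coupling $\beta$ on every bond of $V\cup V'$. Put a field $B\ge\lambda$ in the layers
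above $H$ and a field $-B$ in the layers below $1-H$. The field $b(l)$ in the layer $l$ is then
nondecreasing in $l$ and satisfies $b(1-l)=-b(l)$. Hence $b(k+j)\ge|b(k+1-j)|$ for $j\ge1$,
and we have a folded model. As $B\to\infty$ it converges to the auxiliary model, and
\begin{equation}\label{eq:sm}
 \av{s_{(u,k+j)}}\;\to\;\tfrac12\big(m(k+j)-m(k+1-j)\big)\qquad(1\le j\le H-k)\,.
\end{equation}
Whenever we fold, we derive an inequality between expectations at finite $B$ and then let
$B\to\infty$, without further mention. For example, Proposition~\ref{pr:mono}(i) with $j=1$
gives
\begin{equation}\label{eq:mmono}
 m(0)\le0\le m(1)\le\dots\le m(H)\le1\,.
\end{equation}

For an interval $I\subseteq\{1,\dots,H\}$ we introduce the averages
\[
 X_I:=\frac1{|I|}\sum_{k\in I}\sigma_{(0,k)},\qquad
 \bar X_I:=\frac1{|I|\,L^2}\sum_{k\in I}\sum_{u\in\T_L}\sigma_{(u,k)}\,.
\]
They show that one column above the middle plane is unlikely to have a negative
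magnetization over a length much larger than $\log H$. This is our bound on the width of
the interface.

\begin{prop}\label{pr:width}
If $|I|$ is even, then
\[
 \e\,(X_I-\bar X_I)^2\le\frac{C\log H}{|I|},\qquad\e\,(\bar X_I)_-\le H^{-4}\,.
\]
\end{prop}

\begin{proof}
Regard each column as a single spin $\xi_u\in\{-1,1\}^{2H}$, and include the vertical bonds,
the fields and the boundary conditions in $\nu$. Apply (R2) with $w=\ind_I/|I|$. By
translation invariance and Parseval's identity,
\[
 \e\,(X_I-\bar X_I)^2\;\le\;\frac1{|I|\,L^2}\sum_{p\ne0}\frac1{2\beta(2-\cos p_1-\cos p_2)}
 \;\le\;\frac{C\log L}{|I|}\,.
\]

Let $S_k$ be the sum of the spins in the layer $k$. Fold at a level $1\le k\le H-1$. On the
layer $k+1$ we have $q_x=2\lambda$, so Proposition~\ref{pr:mono}(ii) gives
$\e\exp(-2\lambda(S_k+S_{k+1}))\le1$. Hence $\e\,(S_k+S_{k+1})_-\le1/(2\lambda)$. Splitting
$I$ into consecutive pairs, we get $\e\,(\bar X_I)_-\le1/(4\lambda L^2)\le H^{-4}$.
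\end{proof}

\subsection{Two bounds for the model without defect}

The first bound concerns the contacts of the interface with the middle plane. It is a
quantitative three-dimensional counterpart of the rigidity proved in \cite{JL} for $d\ge4$.

\begin{prop}\label{pr:contact}
There is $n_0$ such that, for all $n\ge n_0$, $1\le h\le n$ and $u\in D_n$,
\[
 \av{\sigma_{(u,1)}}^\pm_{n,h,0}\;\ge\;\frac c{\log n}\,.
\]
\end{prop}

\begin{proof}
We use the auxiliary model with $H:=2n$. Let $W\le H/2$ be an even integer, to be chosen, and
let $c_1\in(0,1]$ be the constant of Lemma~\ref{le:cube}. We first show that, with
$c_2:=c_1^2(\tanh\beta)^5$,
\begin{equation}\label{eq:twopoint}
 \e\big[\sigma_{(0,i)}\sigma_{(0,l)}\big]\;\ge\;c_2-m(W)\qquad
 \text{for }1\le i<l\le W\text{ with }l-i\text{ odd.}
\end{equation}
Fold at level $k:=(i+l-1)/2$, so that $y:=(0,l)$ has mirror image $y'=(0,i)$. Condition on the
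set $\cC$ of Proposition~\ref{pr:cluster}, and suppose that $y\notin\cC$. Let $r$ be the largest
integer in $[0,l-k-1]$ such that $Q_r(y)\cap\cC=\emptyset$. We choose a site
$z\in V\setminus\cC$ as follows.
\begin{itemize}
\item If $r=l-k-1$, we take $z:=(0,k+1)\in Q_r(y)$. Then $\kappa_z=\beta$.
\item Otherwise $Q_{r+1}(y)\subseteq V$ meets $\cC$, so a path of at most three bonds in $V$
leads from $Q_r(y)$ to $\cC$. We take for $z$ the site preceding the first visit of this
path to $\cC$.
\end{itemize}
In both cases the conditional coupling between $z$ and $z'$ is at least $\beta$, and $z$ is
joined to $Q_r(y)$ by a path of at most two bonds in $V\setminus\cC$. By GKS and
Lemma~\ref{le:cube},
\[
 \av{\sigma_y\sigma_{y'}|\cC}\;\ge\;\av{\sigma_y\sigma_z|\cC}\av{\sigma_z\sigma_{z'}|\cC}
 \av{\sigma_{z'}\sigma_{y'}|\cC}\;\ge\;c_2\,.
\]
If $y\in\cC$, then $\sigma_y\sigma_{y'}=-1$. Thus
$\av{\sigma_y\sigma_{y'}}\ge c_2-2\av{s_y}$, and \eqref{eq:twopoint} follows from
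\eqref{eq:sm} and \eqref{eq:mmono}.

Now let $I:=\{1,\dots,W\}$, and write $X_I=X^{\rm e}+X^{\rm o}$ by separating the even and odd
layers. Since $X_I^2\ge4X^{\rm e}X^{\rm o}$, \eqref{eq:twopoint} gives
$\e X_I^2\ge c_2-m(W)$. On the other hand, translation invariance gives
$\e X_I^2=\e(X_I-\bar X_I)^2+\e\bar X_I^2$, and
\[
 \e\bar X_I^2\;\le\;\e|\bar X_I|\;=\;\e\bar X_I+2\,\e(\bar X_I)_-\;\le\;m(W)+2H^{-4}
\]
by Proposition~\ref{pr:width}. Therefore
\[
 2\,m(W)\;\ge\;c_2-\frac{C\log H}W-2H^{-4}\,.
\]
We choose $W:=2\lceil K\log H\rceil$ with $K$ a large constant. For large $n$ we obtain
$m(W)\ge c_2/4$. Since $m(0)\le0$, there is a level $0\le k<W$ such that
\begin{equation}\label{eq:jump}
 m(k+1)-m(k)\;\ge\;\frac{c_2}{4W}\;\ge\;\frac c{\log n}\,.
\end{equation}

Fold at this level, and let $\Lambda:=D_n\times\{k+1,\dots,k+h\}\subseteq V$. Since
$k+h\le H$, we have $p_x\le2\lambda$ on $\Lambda$. We lower every $q_x$ to $0$, and we raise
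$p_x$ to $2\lambda$ on $\Lambda$ and to $+\infty$ elsewhere. By Proposition~\ref{pr:mono}(i),
this does not decrease $\av{s_{(u,k+1)}}$. The result is a vertical translate of the Dobrushin
model in $\Lambda_{n,h}$, with fields $\lambda$ and $-\lambda$ in its two halves. In that model
$\av{s_x}=\av{\sigma_x}$ by symmetry. Removing the fields changes $\av{\sigma_x}$ by at most
$\lambda|\Lambda_{n,h}|\le1/n$. Together with \eqref{eq:sm} and \eqref{eq:jump}, this proves the
claim.
\end{proof}

The second bound concerns the cost of confining the interface.

\begin{prop}\label{pr:cost}
For all $n,h\ge1$,
\[
 \tau_{n,h}(0)\;\le\;\tau(0)+C\big(h^{-1/24}+h/n\big)\,.
\]
\end{prop}

\begin{proof}
By \eqref{eq:lateral} it suffices to show that $\theta_N-\tau(0)\le CN^{-1/24}$. We compare the
auxiliary model with its \emph{plus version}, which has plus spins above and below and field
$\lambda$ everywhere. Let $m^+(k)$ be the magnetization of the plus version.

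\smallskip
\emph{Step 1: a layer that hardly feels the interface.} We claim that for large $H$
\begin{equation}\label{eq:layer}
 m^+(k_0)-m(k_0)\;\le\;CH^{-1/12}\qquad\text{for some }1\le k_0\le H/2\,.
\end{equation}
Let $r:=\lfloor H^{1/5}\rfloor$. The interval $[1,H/2]$ contains at least $H/(100r)$ disjoint
intervals of the form $\{k-16r,\dots,k+16r+1\}$. By \eqref{eq:mmono}, one of them satisfies
$m(k+16r+1)-m(k-16r)\le100r/H$. Fold at this level $k$, and set
\[
 Q:=Q_{8r}\big((0,k+8r+1)\big)\subseteq V,\qquad I:=\{k+7r+1,\dots,k+9r\}\,.
\]
Let $\av{\cdot}^+_Q$ be the zero-field Ising measure on $Q$ with the boundary spins of $Q$ fixed
to $+1$, and let $\alpha:=\av{X_I}^+_Q$.

By Proposition~\ref{pr:cluster}, the probability that $\cC$ meets $Q$ is at most
$\sum_{x\in Q}\av{s_x}$, and by \eqref{eq:sm} the limit of this sum is at most $Cr^4/H$. When
$\cC$ does not meet $Q$, Lemma~\ref{le:abs} applies to the conditional measure. Hence
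\[
 \e|X_I|\;\ge\;\alpha-C/r-Cr^4/H\,.
\]
Proposition~\ref{pr:width} gives
\[
 \e\,(X_I)_-\;\le\;\e|X_I-\bar X_I|+\e(\bar X_I)_-\;\le\;C\sqrt{(\log H)/r}\,.
\]
Since $\e X_I=\e|X_I|-2\,\e(X_I)_-$, the average of $m$ over $I$ is at least
$\alpha-CH^{-1/12}$. In the plus version we freeze the boundary of $Q$ to $+1$ and then remove
the field. This shows that the average of $m^+$ over $I$ is at most $\alpha+\lambda|Q|$. Thus
\eqref{eq:layer} holds for some $k_0\in I$.

\smallskip
\emph{Step 2: inserting a wall.} Add a field $\eta\ge0$ on the layer $k_0$, both in the
auxiliary model and in its plus version. Let $\Psi(\eta)$ be $L^{-2}$ times the logarithm of the
ratio of the partition functions, with the plus version in the numerator. Then $\Psi'(\eta)$ is
the difference of the two magnetizations in the layer $k_0$.

The two models, taken independent, form a folded model with $\kappa\equiv0$, the plus version
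living on $V$. In this folded model $\Psi'(\eta)=2\av{s_{(0,k_0)}}$, and $\eta$ enters only
through $q$. By Proposition~\ref{pr:mono}(i) and \eqref{eq:layer},
\[
 0\le\Psi'(\eta)\le\Psi'(0)\le CH^{-1/12}\,.
\]
Moreover, a spin in the layer $k_0$ equals $-1$ with probability at most $e^{12\beta-2\eta}$,
so $\Psi'(\eta)\le2e^{12\beta-2\eta}$. The geometric mean of these two bounds is
$CH^{-1/24}e^{-\eta}$. Integrating,
\[
 \Psi(\infty)-\Psi(0)\;\le\;CH^{-1/24}\,.
\]

At $\eta=\infty$ the layer $k_0$ is frozen to $+1$, and the contributions of the layers above it
cancel. Removing the fields $\pm\lambda$ changes $\Psi$ by at most $4\lambda H$. Up to this
error, $\Psi(\infty)=\theta_{L,H+k_0-1}$ and $\Psi(0)=\theta_{L,2H}$. By \eqref{eq:lateral} and
the monotonicity of $\theta_N$, we obtain
\[
 \theta_{\lfloor3H/2\rfloor}-\theta_{2H}\;\le\;CH^{-1/24}\,.
\]
For large $N$, the choice $H=\lfloor2N/3\rfloor$ gives
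$\theta_N-\theta_{\lceil5N/4\rceil}\le CN^{-1/24}$. We iterate this inequality and sum the
resulting geometric series. Since $\theta_N\downarrow\tau(0)$, the proof is complete.
\end{proof}

\section{A lower bound on the partition function}\label{sec:lb}

We now switch on the defect. We bound $Z^\pm/Z^+$ from below by forcing the interface to
return to the defect along a grid, and we estimate the gain in each cell of the grid.

\subsection{The gain in one cell}

\begin{prop}\label{pr:gain}
For $n\ge n_0$, $1\le h\le n$ and every inhomogeneous defect,
\[
 \tau_{n,h}(\gep)\;\le\;\tau_{n,h}(0)-\frac c{\log n}\cdot\frac1{n^2}\sum_{u\in D_n}\gep_u\,.
\]
\end{prop}

\begin{proof}
Write $x=(u,1)$ and $x'=(u,0)$, and let $v\in[0,1]$. Omitting the subscripts $n,h$, we have
\begin{equation}\label{eq:deriv}
 -\frac{\dd}{\dd v}\,\tau_{n,h}(v\gep)\;=\;\frac\beta{n^2}\sum_{u\in D_n}\gep_u
 \big(\av{\sigma_x\sigma_{x'}}^+_{v\gep}-\av{\sigma_x\sigma_{x'}}^\pm_{v\gep}\big)\,.
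\end{equation}
Following \cite{LP}, we bound the bracket with (R1). Reflection in the defect plane gives
$\av{\sigma_{x'}}^+=\av{\sigma_x}^+$ and $\av{\sigma_{x'}}^\pm=-\av{\sigma_x}^\pm$. Hence
\begin{equation}\label{eq:LP}
 \av{\sigma_x\sigma_{x'}}^+_{v\gep}-\av{\sigma_x\sigma_{x'}}^\pm_{v\gep}
 \;\ge\;2\,\av{\sigma_x}^+_{v\gep}\,\av{\sigma_x}^\pm_{v\gep}\,.
\end{equation}

For the first factor, take $z:=(u,h+1)$. The cube $Q_h(z)$ lies in the layers $k\ge1$ and contains
$x$, and the spin at $z$ is fixed to $+1$. By GKS and Lemma~\ref{le:cube},
$\av{\sigma_x}^+_{v\gep}\ge\av{\sigma_x\sigma_z}^{\mathrm f}_{Q_h(z)}\ge c_1$.

For the second factor, note that the Dobrushin model is a folded model with respect to the
defect plane. Here $q\equiv0$, $\av{s_x}=\av{\sigma_x}^\pm$ and $\kappa_x=\beta(1-v\gep_u)$. By
Propositions~\ref{pr:mono}(i) and~\ref{pr:contact},
$\av{\sigma_x}^\pm_{v\gep}\ge\av{\sigma_x}^\pm_0\ge c/\log n$. It remains to integrate
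\eqref{eq:deriv} over $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

The upper bound in \eqref{eq:main}, as well as the monotonicity of $F$, follows from
\eqref{eq:deriv}, because the bracket there lies in $[0,2]$. The lower bound in \eqref{eq:main}
is a particular case of \eqref{eq:inhom}, which we now prove.

Let $n\ge n_0$ and $h:=\lfloor\sqrt n\rfloor$. We apply \eqref{eq:tile} with $h'=N$, and
Proposition~\ref{pr:gain} in each of the $j^2$ cells. The cells cover all but $N^2-j^2n^2$
columns, and $\lim_N(1-j^2n^2/N^2)\le2/n$. Therefore
\[
 \limsup_{N\to\infty}\tau_{N,N}(\gep)\;\le\;\tau_{n,h}(0)-\frac{c\,\bar\gep}{\log n}+\frac Cn
 \;\le\;\tau(0)-\frac{c\,\bar\gep}{\log n}+\frac C{n^{1/48}}\,,
\]
where the second inequality is Proposition~\ref{pr:cost}.

Choose $n:=\lceil(K/\bar\gep)^{96}\rceil$. Then
\[
 n^{-1/48}\;=\;n^{-1/96}\cdot n^{-1/96}\;\le\;\frac{\bar\gep}K\cdot\frac{96}{\log n}\,.
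\]
If $K$ is a large enough constant, then $n\ge n_0$ and the error term is at most half of the
gain. Since $\log n\le C\log(2/\bar\gep)$, we obtain \eqref{eq:inhom}.\qed

\subsection{Proof of Theorem~\ref{th:gibbs}}\label{sec:gibbs}

We again fold the Dobrushin model along the defect plane. Shrinking the box amounts to sending
some of the $p_y$ to $+\infty$. By Proposition~\ref{pr:mono}(i), $\av{s_x}$ and $\av{s_x^2}$
therefore decrease as the box grows. Their limits do not depend on the sequence of boxes, so they
are invariant under horizontal translations. This shows that $M_\gep(k)$ is well defined, and
$M_\gep(1-k)=-M_\gep(k)$ by symmetry.

Let $x=(0,1)$. Since $\sigma_x\sigma_{x'}=1-2s_x^2$, the limit
$e^\pm_\gep:=\lim_n\av{\sigma_x\sigma_{x'}}^\pm_{n,n,\gep}$ exists as well. We define $e^+_\gep$ and
$e^{\mathrm f}_\gep$ in the same way with plus and free boundary conditions; these limits are
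monotone by GKS. Monotonicity in the volume and dominated convergence allow us to pass to the
limit in \eqref{eq:deriv}:
\begin{equation}\label{eq:Fint}
 F(\gep)\;=\;\beta\int_0^\gep\big(e^+_v-e^\pm_v\big)\,\dd v\,.
\end{equation}

\smallskip
\emph{Positivity.} Suppose that $M_\gep(1)=0$ for some $\gep>0$, and let $v\le\gep$. By
monotonicity in $\kappa$ we have $M_v(1)=0$. For neighbors $y,z$ in the upper half of the box,
the event $\{s_y\ne0,s_z\ne0\}$ has probability at least $c$, and so
$\av{s_ys_z}\ge c\tanh(2\beta)$ by GKS. Proposition~\ref{pr:mono}(iii) then gives
$M_v(k)\ge c\,M_v(k+1)$ for $k\ge1$. Hence $M_v(k)=0$ for all $k$.

Fix $R$. By Proposition~\ref{pr:cluster}, under $\av{\cdot}^\pm_{n,n,v}$ the probability that $\cC$
meets $\Lambda_{R,R}$ tends to zero as $n\to\infty$. On the complementary event, GKS shows that
$\av{\sigma_x\sigma_{x'}|\cC}\ge\av{\sigma_x\sigma_{x'}}^{\mathrm f}_{R,R,v}$. Letting first $n$ and
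then $R$ tend to infinity, we get $e^\pm_v\ge e^{\mathrm f}_v$. By Lemma~\ref{le:free},
$e^{\mathrm f}_v=e^+_v$ for almost every $v$. So \eqref{eq:Fint} gives $F(\gep)\le0$, which
contradicts Theorem~\ref{th:main}.

\smallskip
\emph{Monotonicity in $k$.} This is the argument of \cite{MM}. Let $1\le k<n$. We fold at level
$k$ as in \S\ref{sec:aux}, imposing the boundary condition of $\Lambda_{n,n}$ through fields
$\pm B$ in a larger box that is symmetric about this level. In each column the field is
nondecreasing and antisymmetric about the defect plane, so $p,q\ge0$.

The only difference with \eqref{eq:st} is that a bond $\{y,z\}$ of $V$ with coupling $K=\beta$ may
have a mirror image with a smaller coupling $K'$. This pair of bonds contributes
\[
 (K+K')(s_ys_z+t_yt_z)+(K-K')(s_yt_z+t_ys_z)
\]
to the exponent, with nonnegative coefficients. Expand all exponentials except the single-site
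factors $e^{-2\kappa_ys_y^2}$. These factors are even in $s_y$ and in $t_y$, so every monomial
has a nonnegative sum. Hence $\av{s_{(0,k+1)}}\ge0$. Letting $B$ and then $n$ tend to infinity
gives $M_\gep(k+1)\ge M_\gep(k)$.

Finally, every mixture of the plus and minus states has the same magnetization in the layers $0$
and $1$, whereas $M_\gep(0)<0<M_\gep(1)$.\qed

\begin{rem}\label{rem:sharp}
If the interface is rigid without the defect, meaning that $M_0(1)>0$, then \eqref{eq:LP} and
\eqref{eq:Fint} give $F(\gep)\ge c\,\gep$ at once. In the rough phase, the analogy with the Gaussian
free field \cite{BV} suggests that $F(\gep)$ is of order $\gep/\sqrt{\log(1/\gep)}$. Our lower bound
misses this by the square root of a logarithm. The loss comes from Proposition~\ref{pr:contact},
where the expected order is $1/\sqrt{\log n}$. The poor exponent in Proposition~\ref{pr:cost}
affects only the constant in \eqref{eq:main}.

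We have not studied the tails of the height of the localized interface. In particular, we do not
prove an analogue of the logarithmic bound on its maximum obtained in \cite{OV} for $\Z^2$.
\end{rem}

\appendix

\section{Some properties of the supercritical phase}\label{sec:app}

\begin{lem}\label{le:cube}
There is $c_1>0$ such that $\av{\sigma_x\sigma_y}^{\mathrm f}_{Q_r}\ge c_1$ for all $r\ge0$ and all
$x,y\in Q_r$.
\end{lem}

\begin{proof}
Let $\ell$ be as in (R3). If $r<\ell$, the correlation is at least $(\tanh\beta)^{6\ell}$. If
$r\ge\ell$, choose in $Q_r$ a slab of thickness $2\ell+1$ that contains $x$ and is orthogonal to the
first axis. Choose another one that contains $y$ and is orthogonal to the second axis. The two slabs
have a common site $w$. We go from $x$ to the center of the first slab, then to $w$, then to the
center of the second slab, and then to $y$. By GKS and (R3), the correlation is at least $c^4$.
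\end{proof}

\begin{lem}\label{le:abs}
Consider a ferromagnet with nonnegative fields whose graph contains $Q:=Q_{8r}$, with coupling
$\beta$ on the bonds of $Q$. Let $X$ be the average of the spins over a nonempty set
$U\subseteq Q_r$. Then $\av{|X|}\ge\av{X}^+_Q-C/r$.
\end{lem}

\begin{proof}
We use the Edwards--Sokal coupling, with a ghost vertex for the fields. Given the bond configuration
$\omega$, choose a cluster containing the largest number $N(\omega)$ of sites of $U$, and let $\zeta$
be its spin. Then $\av{\zeta X|\omega}=N(\omega)/|U|$, whether or not this cluster contains the ghost.
Therefore $\av{|X|}\ge\av{N}/|U|$. The function $N$ is increasing, and the restriction of $\omega$
to $Q$ dominates $\phi^0$, so $\av N\ge\phi^0(N)$.

On the uniqueness event of (R4), all the sites of $U$ that are connected to $\partial Q_{2r}$ belong
to one cluster. Thus
\[
 \phi^0(N)\;\ge\;\sum_{x\in U}\phi^0(x\leftrightarrow\partial Q_{2r})-C|U|/r\,.
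\]
By (R4), a monotone coupling of $\phi^0$ and $\phi^1$ has a disagreement in $Q_{2r}$ with probability
at most $C/r$. So we may replace $\phi^0$ by $\phi^1$ in the sum, at the price of changing $C$.
Finally, $\phi^1(x\leftrightarrow\partial Q_{2r})\ge\phi^1(x\leftrightarrow\partial Q)=\av{\sigma_x}^+_Q$.
\end{proof}

The last lemma is proved by interpolating the boundary field, as in \cite{Bo,Se}.

\begin{lem}\label{le:free}
One has $e^+_\gep=e^{\mathrm f}_\gep$ for almost every $\gep\in[0,1]$.
\end{lem}

\begin{proof}
By GKS, $e^+_\gep\ge e^{\mathrm f}_\gep$. Let $Y^\eta_\gep$ and $\av{\cdot}^\eta_\gep$ be the partition
function and the expectation in $\Lambda_{n,h}$ with free boundary conditions and field $\eta$ on the
layers $h$ and $1-h$. Then
\begin{equation}\label{eq:interp}
 \log\frac{Y^\beta_0}{Y^\beta_1}-\log\frac{Y^0_0}{Y^0_1}\;=\;
 \int_0^\beta\sum_x\big(\av{\sigma_x}^\eta_0-\av{\sigma_x}^\eta_1\big)\,\dd\eta\,,
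\end{equation}
where the sum runs over these two layers.

We have $|\log Y^\beta_\gep-\log Z^+_{n,h}(\gep)|\le Cnh$. On each defect bond, the correlation in a
plus box is at least $e^+_\gep$, and the correlation in a free box is at most $e^{\mathrm f}_\gep$.
Differentiating in $\gep$, we find that the left side of \eqref{eq:interp} is at least
\[
 \beta n^2\int_0^1(e^+_\gep-e^{\mathrm f}_\gep)\,\dd\gep-Cnh\,.
\]
On the right side, let $x$ be at distance more than $h$ from the lateral boundary. By GKS, both
magnetizations at $x$ lie between the two values considered in (R5) with $K=h-2$. Dividing by $n^2$
and letting $n\to\infty$, we obtain
\[
 \beta\int_0^1(e^+_\gep-e^{\mathrm f}_\gep)\,\dd\gep\;\le\;2\int_0^\beta\delta_{h-2}(\eta)\,\dd\eta\,.
\]
The right side tends to zero as $h\to\infty$, by (R5) and dominated convergence.
\end{proof}

\end{document}
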